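\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\Ad{{\mathbb A}}
\def\L{{\mathcal L}}
\def\K{{\mathcal K}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\B{{\mathcal B}}
\def\OO{{\mathcal O}}
\def\p{{\mathfrak p}}
\def\n{{\mathfrak n}}
\def\fa{{\mathfrak a}}
\def\ee{{\mathbf e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Iw}{Iw}

\title{Slopes of $\L$-invariants of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

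\begin{document}

\begin{abstract}
We determine the limiting distribution of the slopes of $\L$-invariants of Hilbert newforms of fixed level and growing weight. The primes may have any residue characteristic, residue degree and ramification, and the residual representation is arbitrary. We require that the forms come from a definite quaternion algebra and that one weight dominates at each prime considered. The slopes at a single prime follow the uniform law that Bergdall and Pollack conjectured over $\QQ$, and the slopes at different primes are independent. In particular, almost all of these $\L$-invariants are non-zero. The proof combines the Greenberg-Stevens formula with a Wronskian estimate and an archimedean bound for congruences between eigenforms.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a Hilbert newform of even weight $(k_\tau)$ and trivial character over a totally real field $F$, and let $\p$ be a prime above $p$ that divides the level exactly once. Fix an embedding $\sigma\colon F_\p\to\overline\QQ_p$. Following Greenberg and Stevens \cite{gs}, one varies $k_\sigma$ $p$-adically and differentiates the $U_\p$-eigenvalue to obtain the $\L$-invariant
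\[
\L_\p(f)=-2\,\frac{\partial\log a_\p}{\partial k_\sigma}.
\]
For the comparison with the invariants of Fontaine-Mazur and Teitelbaum, see \cite{col,zhang,gr,bdi}. These numbers govern the exceptional zeros of $p$-adic $L$-functions \cite{gs,bdj}. They are expected to be non-zero, as is known for elliptic curves over $\QQ$ by \cite{bdgp}.

For $F=\QQ$, the computations of Gr\"af \cite{graef} and of Anni, B\"ockle, Gr\"af and Troya \cite{abgt} showed that most $\L$-invariants have negative slope. The authors of \cite{abgt} ask how the slopes grow with the weight and how they separate according to the eigensystem modulo $p$. They also raise the question of non-vanishing. Bergdall and Pollack \cite{bp} then conjectured that the slopes in weight $k$ become equidistributed on $[-\frac{(p-1)k}{2(p+1)},0]$. The closest earlier result is due to An \cite{an}. He proves this conjecture for $p\geq 11$ and for irreducible residual representations that are reducible and very generic at $p$. His proof rests on the ghost theorem of \cite{ltxz}, which is specific to $\GL_2(\QQ_p)$. We know of no such result in the literature for $F\neq\QQ$.

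The purpose of this article is to prove a distribution law over every totally real field, for arbitrary completions $F_\p$ and at several primes at once. Let $S$ be a non-empty set of primes above $p$. For $\p\in S$ let $q_\p$ be its norm, let $v_\p$ be the valuation that is $1$ on a uniformizer of $F_\p$, and choose an embedding $\sigma_\p$ of $F_\p$. Let $w$ be the sum of the numbers $k_\tau-2$ over the remaining embeddings $\tau$ of the fields $F_\p$, $\p\in S$. Put
\begin{equation}\label{notation}
\begin{gathered}
k=\min_{\p\in S}k_{\sigma_\p},\qquad \kappa=\max_\tau k_\tau,\qquad D=\prod_\tau(k_\tau-1),\\
m_\p=\frac{q_\p-1}{2(q_\p+1)}(k_{\sigma_\p}-2),\qquad
\delta=\Bigl(\frac{(w+\log\kappa)\,\kappa\log\kappa}{k^2}\Bigr)^{1/3}.
\end{gathered}
\end{equation}
Let $\F$ be the set of newforms of weight $(k_\tau)$ and level $\n\prod_{\p\in S}\p$ with given Atkin-Lehner signs at $S$. One may also prescribe the residual representation. If $[F:\QQ]$ is odd, we assume that some prime divides $\n$ exactly once. Our main result, Theorem~\ref{main}, states that for all $x\in[0,1]^S$
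\[
\#\{f\in\F : v_\p(\L_\p(f))\geq -x_\p m_\p\text{ for all }\p\in S\}
=\#\F\cdot\prod_{\p\in S}x_\p+O(\delta D).
\]
The total number of newforms has order of magnitude $D$, so this is an equidistribution theorem whenever $\delta\to0$. There are two basic cases, and in both $\delta=O(k^{-1/3}(\log k)^{2/3})$. In the first, $\p$ is any prime, $k_\sigma$ grows and the other weights are fixed. In the second, the weight is parallel and the primes in $S$ have degree one. We also prove that at most $O((w+\log k)D/k)$ of the forms have a vanishing $\L$-invariant (Theorem~\ref{nonvan}). Parallel weight at a prime with $F_\p\neq\QQ_p$ is not covered, see Remark~\ref{limits}.

As in \cite{tei90,graef,an}, we realize the $\L$-invariants as the eigenvalues of one operator. We show that its resolvent equals an explicit projection, up to terms of small norm and of small rank. This is a local problem at each vertex of the Bruhat-Tits tree, and we solve it with a Wronskian. A perturbation of small rank can move all the eigenvalues of a matrix, but only if the eigenvectors are extremely close to being linearly dependent. Our eigenvectors are Hecke eigenforms, and the product formula excludes this. The division of the argument resembles the proof of the circular law for random matrices \cite{tv}. The use of integrality to control small singular values is in the spirit of \cite{lueck}.

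Sections~\ref{sec2} and~\ref{sec3} introduce the spaces of forms and the operator. Section~\ref{sec4} contains the local estimate, which is applied to the resolvent in Section~\ref{sec5}. In Section~\ref{sec6} we bound congruences between eigenforms. Section~\ref{sec7} provides the dimension counts for general levels and residual representations, and Section~\ref{sec8} completes the proof.

\section{Quaternionic forms and their norms}\label{sec2}

We fix embeddings of $\overline\QQ$ into $\CC$ and $\overline\QQ_p$, and normalize $|p|=p^{-1}$. Our coefficient field $E$ is a finite extension of $\QQ_p$, which we enlarge whenever convenient. We keep the notation \eqref{notation} and write $n_\tau=k_\tau-2$ and $n_\p=n_{\sigma_\p}$. We always assume $k\geq4$ and $w\leq k-2$. The letter $C$ and all implied constants denote quantities that depend on $F$, $p$ and the level, but not on the weight or on $E$. We say that $\delta$ is \emph{small} if it is less than a suitable such constant. Put $\eta=p^{-\delta k}$ and note that
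\begin{equation}\label{delta}
\delta k\geq\delta^{-2}(w+\log\kappa).
\end{equation}
In particular $\kappa^C\leq\eta^{-1}$ when $\delta$ is small.

All finite-dimensional normed spaces below have orthonormal bases. The \emph{singular values} of a linear map $A$ between two such spaces are the absolute values of its elementary divisors. We write $\rk_t(A)$ for the number of singular values greater than $t$. By the Smith normal form, this is the least codimension of a subspace on which $\|A\|\leq t$. It is also the greatest dimension of a subspace on which $\|Ax\|>t\|x\|$ for $x\ne 0$. Hence
\begin{equation}\label{rank1}
\rk_t(A+A')\leq\rk_t(A)+\rk_t(A'),\qquad \rk_{tt'}(AA')\leq\rk_t(A)+\rk_{t'}(A').
\end{equation}
For an endomorphism $A$ of a space of dimension $N$ and $t<1$, the same descriptions give
\begin{equation}\label{rank2}
N\leq\rk_t(A)+\rk_t(1-A)\leq N+\rk_{t^2}(A-A^2).
\end{equation}

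Let $B$ be a totally definite quaternion algebra over $F$ that is split at $S$. Put $G=B^\times/F^\times$, regarded as an algebraic group, and $\Gamma=G(F)$. Let $\K$ be a compact open subgroup of $G(\Ad_f^S)$ which is a product of local factors. We assume that one factor away from $p$ is torsion-free. For $\p\in S$ choose a uniformizer $\varpi_\p$ and put $\theta_\p=|\varpi_\p|$. Let $\Iw_\p$ be the Iwahori subgroup of matrices that are lower triangular modulo $\p$, and let $\omega_\p=\left(\begin{smallmatrix}0&\varpi_\p\\1&0\end{smallmatrix}\right)$. Set
\[
\E=G(\Ad_f)\big/\K\textstyle\prod_{\p\in S}\Iw_\p .
\]
For each $\p\in S$, this is the set of oriented edges of a disjoint union of Bruhat-Tits trees of $F_\p$, and $\omega_\p$ reverses the edges. The assumption on $\K$ implies that $\Gamma$ acts freely on the vertices of these trees, and that $\Gamma\times\langle\omega_\p:\p\in S\rangle$ acts freely on $\E$. There are finitely many orbits.

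Let $V_\tau$ be the space of polynomials of degree at most $n_\tau$ in $z_\tau$. After splitting $B$ over $E$ at $\tau$, a matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ acts by
\[
(P|g)(z)=\det(g)^{-n_\tau/2}(cz+d)^{n_\tau}P(gz),\qquad gP=P|g^{-1}.
\]
Choose signs $\epsilon_\p$, and let $V$ be the twist of $\bigotimes_\tau V_\tau$ by the character $\prod_{\p\in S}\epsilon_\p^{v_\p(\det)}$ of $\Gamma$. The twist only multiplies the operators $U_\p$ and $W_\p$ below by $\epsilon_\p$. Let $Y$ be the space of $\Gamma$-equivariant maps $\varphi\colon\E\to V$, so that $\dim Y=\#(\Gamma\backslash\E)\cdot D$. It is a direct sum $\bigoplus_{\pi\in\Phi}Y_\pi$ over a finite set $\Phi$ of automorphic representations, with $\dim Y_\pi\leq C$. By the Jacquet-Langlands correspondence, they correspond to distinct Hilbert newforms of weight $(k_\tau)$, trivial character and bounded level. Let $W_\p$ be the involution of $Y$ induced by $\omega_\p$, and put $\Alt_\p=\frac12(1-W_\p)$.

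Lift the elements of $\E$ to $G(\Ad_f)/\K$, equivariantly for $\Gamma$ and the $\omega_\p$. The $S$-component $g_e$ of the lift of $e$ is called the \emph{frame} of $e$. Then $\varphi_e|g_e$ is a polynomial in the variables $z_\tau$ belonging to $S$. Its coefficients lie in the product of the remaining factors of $V$. We measure them with a $\K$-invariant norm, transported by the components of $e$ at the primes above $p$ outside $S$. To a monomial $\prod z_\tau^{j_\tau}$ we attach the degree $y\in\ZZ^S$ with
\[
y_\p=\sum_{\tau\colon F_\p\to E}(j_\tau-n_\tau/2).
\]
This gives a grading $Y=\bigoplus_yY_y$, and $W_\p$ changes the sign of $y_\p$. Let $|\varphi_y|$ be the largest norm of a coefficient of $\varphi$ in degree $y$. For $t\in\{0,\frac12,1\}^S$ consider the norm
\begin{equation}\label{gauss}
\max_y|\varphi_y|\prod_\p\theta_\p^{t_\p y_\p}.
\end{equation}
These are the Gauss norms at the origin, the midpoint and the end of the edges; compare the lattices in \cite{tei93}. They are invariant under $\Iw_\p$ and so do not depend on the frames. We call $t=(\frac12,\dots,\frac12)$ the \emph{midpoint norm}. For $s\in\ZZ_{\geq0}^S$ put
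\begin{equation}\label{snorm}
\|\varphi\|_s=\max_y|\varphi_y|\prod_\p\max\bigl(1,\theta_\p^{y_\p},\theta_\p^{(y_\p-s_\p)/2}\bigr).
\end{equation}
This is a maximum of multiples of the norms \eqref{gauss}. The $W_\p$ are isometries for it. Double coset operators away from $p$ have norm at most $1$ for all these norms.

\section{$\L$-invariants and the derivative of $U_\p$}\label{sec3}

In this section and in Section~\ref{sec5} we fix $\p\in S$. We drop it from the notation $\sigma,n,q,\theta,m,y,s,W,\Alt$ and write $z=z_\sigma$. We expand only in the variables belonging to $\p$. The coefficients are normed by means of the other factors in \eqref{snorm}, and this norm is constant on each tree. With this convention, put $\|\varphi\|_o=\max_y|\varphi_y|$.

Let $o(e)$ be the origin of an edge $e$ and $\bar e$ its opposite. Let $Z$ be the space of $\Gamma$-equivariant maps from the vertices to $V$. Define $\iota\colon Z\to Y$ and $\partial\colon Y\to Z$ by
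\[
(\iota P)_e=P_{o(e)},\qquad(\partial\varphi)_v=\sum_{o(e)=v}\varphi_e,
\]
and give $Z$ the norm $\|\iota P\|_o$. The normalized $U_\p$-operator is $U=\iota\partial W-W$. Thus $(U\varphi)_e$ is the sum of the $\varphi_{\bar f}$ over the edges $f\neq e$ with $o(f)=o(e)$. Put $X=\Alt Y$, and let $H=X\cap\ker\partial$ be the space of harmonic cocycles.

\begin{lem}\label{harm}
The space $H$ is the sum of the $Y_\pi$ that are new at $\p$ with $W=-1$. It is the generalized eigenspace of $U$ for the eigenvalue $1$, and $U=1$ on $H$. The map $\Alt\iota$ is injective, $X=H\oplus\Alt\iota Z$, and $\dim H=\frac mn\dim Y$.
\end{lem}

\begin{proof}
Each $\pi_\p$ is generic and has Iwahori fixed vectors. If it is a twist of the Steinberg representation, then $\partial=0$ and $U=-W$ on $Y_\pi$. Otherwise it is unramified, and $T=\partial W\iota$ acts by a scalar different from $\pm(q+1)$. In this case $U^2-TU+q=0$, so $1$ is not an eigenvalue. Moreover $\partial(1\pm W)\iota=q+1\pm T$ is invertible, so $(1\pm W)\iota$ maps $Z_\pi$ isomorphically onto the two eigenspaces of $W$ in $Y_\pi$. Finally, $\dim X=\frac12\dim Y$ and $\dim Z=\frac1{q+1}\dim Y$ because the actions are free.
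\end{proof}

Let $Y^\dagger\supset Y$ be the space obtained by allowing power series in $z$ that converge on $|z|\leq\theta$. Its norm is $\max_y\theta^y|\varphi_y|$. In frame coordinates, the term of $(U\varphi)_e$ belonging to $f$ is given by the action of
\[
h=g_{\bar f}^{-1}g_e=\begin{pmatrix}\varpi&0\\0&1\end{pmatrix}\begin{pmatrix}a&b\\c&d\end{pmatrix},
\]
where the last matrix lies in $\GL_2(\OO_{F_\p})$ and $d$ is a unit. So $U$ extends to $Y^\dagger$, and all coefficients of $U\varphi$ are bounded by the norm of $\varphi$. Write $Y^\dagger=Y\oplus Y^{\mathrm{hi}}$ and $\varphi=\varphi^{\mathrm{cl}}+\varphi^{\mathrm{hi}}$, where $Y^{\mathrm{hi}}$ consists of the terms with $j_\sigma>n$. On these terms $y\geq(n-w)/2+1$. Let $U_1\colon Y^{\mathrm{hi}}\to Y$ and $U_2\colon Y^{\mathrm{hi}}\to Y^{\mathrm{hi}}$ be the components of $U$. Then $\|U_2\|<1$. Hence $H$ is also the generalized $1$-eigenspace in $Y^\dagger$. We denote the spectral projector onto it by $\pr$.

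With the branch $\log p=0$, put
\[
\ell_h(z)=\log(\sigma(c)z+\sigma(d))-\tfrac12\log\sigma(\det h).
\]
Replacing the weight $k_\sigma$ by $k_\sigma+x$, for $x$ close to $0$, multiplies the term of $U$ belonging to $h$ by $\exp(x\ell_h)$. Let $U'$ be the derivative at $x=0$, in which this term is multiplied by $\ell_h$. To first order, the deformed operator acts on the deformation of $H$ by $1+x\Lambda$, where
\[
\Lambda=\Lambda_\p=\pr U'|_H .
\]
We have $\ell_{hh'}=\ell_h\circ h'+\ell_{h'}$. A change of frames therefore changes $U'$ by a commutator with $U$, and leaves $\Lambda$ unchanged. It follows that $\Lambda$ is compatible with changes of level and commutes with $G(\Ad_f^\p)$. By multiplicity one, it acts on each $Y_\pi\subset H$ by a scalar $\Lambda_\p(\pi)$. For the corresponding newform $f$, the Greenberg-Stevens formula reads
\[
\L_\p(f)=-2\Lambda_\p(\pi),
\]
and we take it as the definition. Multiplying $\L_\p$ by a non-zero constant, or adding a constant, does not affect Theorems~\ref{nonvan} and~\ref{main}.

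\begin{lem}\label{Q}
There is a linear map $Q\colon X\to Y$ with $\Lambda=\pr Q$ on $H$ and
\[
\|Qc\|_o\leq Cn\|c\|_o,\qquad\|Qc-(U'c)^{\mathrm{cl}}\|_o\leq Cn\,\theta^{(n-w)/2}\|c\|_o .
\]
\end{lem}

\begin{proof}
Put $\xi=(1-U_2)^{-1}(U'c)^{\mathrm{hi}}$ and
\[
Qc=U'c-(1-U)\xi=(U'c)^{\mathrm{cl}}+U_1\xi.
\]
Then $\pr Qc=\pr U'c$. The logarithm is bounded on $F_\p^\times$, and $c_{\bar f}=-c_f$. So the coefficient of $z^j$ in $U'c$ has norm at most $C(j+1)\|c\|_o$. Hence the norm of $\xi$ in $Y^\dagger$ is at most $Cn\theta^{(n-w)/2}\|c\|_o$, and both estimates follow.
\end{proof}

\section{Wronskians and logarithms}\label{sec4}

Here $|\cdot|$ denotes the Gauss norm on $E(z)$, and $n\geq2$. We prove a quantitative $p$-adic form of the classical Wronskian argument that bounds orders of vanishing, as used for instance in \cite{bm}.

\begin{lem}\label{wronsk}
If $f_1,\dots,f_r$ are orthonormal polynomials of degree at most $n$, then $|\Wr(f_1,\dots,f_r)|\geq n^{-C_r}$, where $C_r$ depends only on $r$.
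\end{lem}

\begin{proof}
The case $r=1$ is clear. Choose $x\in\OO_E$ such that $f_1(x)$ is a unit. Let $f$ have norm $1$ and lie in the span of $f_2,\dots,f_r$. The reduction of $f-f(x)f_1/f_1(x)$ is non-zero, so it vanishes at $\bar x$ to an order $i$ with $1\leq i\leq n$. The $i$-th Taylor coefficient of $f/f_1$ at $x$ is then a unit. Therefore $Tf=f_1f'-f_1'f$ satisfies $|Tf|\geq|i|\geq1/n$. So $Tf_2,\dots,Tf_r$ are obtained from orthonormal polynomials of degree at most $2n$ by a matrix whose determinant has absolute value at least $n^{1-r}$. We conclude by induction, using $\Wr(Tf_2,\dots,Tf_r)=f_1^{r-2}\Wr(f_1,\dots,f_r)$.
\end{proof}

Let $x_0,\dots,x_q\in\OO_E$ have distinct reductions. For $i\neq j$ let $L_{ij}\in E[\![z-x_j]\!]$ be a primitive of $1/(z-x_i)$ with constant term $O(1)$. Let $J$ be an integer with $n/(q+1)<J\leq n/2$. Consider the space of tuples $\mathbf c=(P,c_0,\dots,c_q)$ of polynomials of degree at most $n$ such that $c_i$ vanishes at $x_i$ to order greater than $n-J$. Put
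\[
G_j=P+\sum_{i\neq j}c_iL_{ij},\qquad
\Psi(\mathbf c)=\Bigl(\sum_ic_i,\ \bigl(G_j\bmod(z-x_j)^J\bigr)_j\Bigr).
\]
Source and target carry the maximum of the Gauss norms.

\begin{prop}\label{local}
We have $\|\Psi(\mathbf c)\|\geq n^{-C}\|\mathbf c\|$ on a subspace of codimension at most $2(q+1)^2$.
\end{prop}

\begin{proof}
Suppose that this fails for a large constant $C$. The exponents $O(1)$ in this proof do not depend on $C$. Then $\|\Psi\|\leq n^{-C}$ on a subspace of dimension greater than $2M^2$, where $M=q+1$. This subspace contains a $\mathbf c\neq0$ with two further properties for every $j$. First, $c_j$ vanishes at $x_j$ to order at least $n-J+M$. Second, the coefficients of $G_j$ in degrees $J,\dots,J+M-1$ are zero.

Since $(q+1)J>n$, we have $|P|=\max_j|P\bmod(z-x_j)^J|$. Hence $\|\mathbf c\|\leq n^{O(1)}\max|c_i|$. We normalize $\max|c_i|=1$. Then $|P|\leq n^{O(1)}$ and $\|\Psi(\mathbf c)\|\leq\varepsilon$, where $\varepsilon=n^{O(1)-C}<1$.

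\emph{Step 1: the span of the $c_i$.} Let $1=t_1\geq\dots\geq t_{q+1}$ be the singular values of the map $(\lambda_i)\mapsto\sum\lambda_ic_i$ on $E^{q+1}$. We have $t_{q+1}\leq\varepsilon$. So there is an $r\leq q$ with
\[
t':=\max(t_{r+1},\varepsilon)\leq\varepsilon^{1/q}t_r .
\]
The Smith normal form gives orthonormal polynomials $f_1,\dots,f_r$ of degree at most $n$, and combinations $\tilde c_i=\sum_l\alpha_{il}f_l$ with $|c_i-\tilde c_i|\leq t'$. We have $\max|\alpha_{il}|=1$. Let $A$ be the set of $j$ with $|c_j|\geq t_r$; it is not empty. The vector $(1,\dots,1)$ and the standard basis vectors with index outside $A$ are orthonormal. Their images have norm less than $t_r$, and there are $q+2-\#A$ of them. Therefore
\begin{equation}\label{support}
\#A\geq r+1 .
\end{equation}

\emph{Step 2: a lower bound.} Put
\[
\phi=P+\sum_i\tilde c_i\log(z-x_i),\qquad\Delta=\Wr(f_1,\dots,f_r,\phi).
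\]
Column operations remove the undifferentiated logarithms. So $\Delta$ is a rational function which does not depend on their branches. Moreover, $\tilde\Delta=\Delta\prod_i(z-x_i)^r$ is a polynomial with
\begin{equation}\label{degree}
\deg\tilde\Delta\leq(r+1)n+r(q+1).
\end{equation}
Number the $f_l$ so that some $\alpha_{ir}$ is a unit. Jacobi's identity gives
\[
\left(\frac{\Wr(f_1,\dots,f_{r-1},\phi)}{\Wr(f_1,\dots,f_r)}\right)'
=\frac{\Wr(f_1,\dots,f_{r-1})\,\Delta}{\Wr(f_1,\dots,f_r)^2}.
\]
The quotient on the left is a rational function plus $\sum_i\alpha_{ir}\log(z-x_i)$. So the residues of its derivative in the residue disc of $x_i$ add up to $\alpha_{ir}$. This derivative therefore has Gauss norm at least $1$. By Lemma~\ref{wronsk},
\begin{equation}\label{lower}
|\tilde\Delta|=|\Delta|\geq n^{-O(1)}.
\end{equation}

\emph{Step 3: approximate zeros.} Let $j\in A$ and choose $l$ with $|\alpha_{jl}|\geq t_r$. Replacing $f_l$ by $\tilde c_j$ multiplies $\Delta$ by $\alpha_{jl}$. Expand the resulting determinant at $x_j$, using
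\[
\phi=\tilde G_j+\tilde c_j\log(z-x_j),\qquad\tilde G_j=P+\sum_{i\neq j}\tilde c_iL_{ij}.
\]
Remove $\log(z-x_j)$ from the last column, and multiply that column by $\prod_i(z-x_i)^r$. The first $r$ columns are integral. The coefficients of the last column in degrees at most $n+2M$ are bounded by $n^{O(1)}$.

In the column of $\tilde c_j$, the coefficients in degrees below $n-J+M-r$ are bounded by $t'$. In the last column, those in degrees below $J+M$ are bounded by $n^{O(1)}t'$; here we use $J\leq n-J$. Hence the Taylor coefficients of $\tilde\Delta$ at $x_j$ in degrees below $n+2M-r$ are bounded by
\[
n^{O(1)}t'/t_r\leq n^{O(1)}\varepsilon^{1/q}.
\]
For large $C$ this is less than $|\tilde\Delta|$, by \eqref{lower}. Scale $\tilde\Delta$ to have norm $1$. By \eqref{support}, its reduction has at least
\[
(r+1)(n+2M-r)\geq(r+1)(n+q+2)
\]
zeros, counted with multiplicity. This contradicts \eqref{degree}.
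\end{proof}

\section{The resolvent of $\Lambda$}\label{sec5}

We return to the setting of Section~\ref{sec3}. Besides $\|\cdot\|_s$ we use the norm
\[
\|\varphi\|_s^*=\max_y|\varphi_y|\min\bigl(1,\theta^y,\theta^{(y+s)/2}\bigr),
\]
for which $W$ is also an isometry. We have $\|\varphi\|_s^*\leq\|\varphi\|_o\leq\|\varphi\|_s$. If $\varphi$ has pure degree $y$, then
\begin{equation}\label{w1}
\theta^{-s}\|\varphi\|_s^*=\theta^{\max(|y|-s,0)}\|\varphi\|_s .
\end{equation}
If moreover $|y|\leq s$, then
\begin{equation}\label{w2}
\|\varphi\|_o\leq\theta^{(s-|y|)/2}\|\varphi\|_s,\qquad\|\varphi\|_s^*\leq\theta^{(s-|y|)/2}\|\varphi\|_o .
\end{equation}
For $\lambda\in E$ define
\[
\B\colon X\oplus Z\to X\oplus Z,\qquad\B(c,P)=\bigl(\lambda c+\Alt(\iota P-Qc),\ \partial c\bigr).
\]
We give $X$ the norm $\|\cdot\|_s$ in the source and the norm $\|\cdot\|_s^*$ in the target.

\begin{prop}\label{core}
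Let $b=\lceil C_0\log n\rceil$ for a sufficiently large constant $C_0$, and assume $s+b+w<m$. Suppose that $|\lambda|=\theta^{-s}$, or that $s=0$ and $\lambda=O(1)$. Then $\B$ is bounded below by $n^{-C}$ on a subspace of codimension $O((w+\log n)D/n)$.
\end{prop}

\begin{proof}
Put $J=n/2-s-b-w$, so that $n/(q+1)<J\leq n/2$. Decompose $Y$ into three parts: the monomials with $|y|\leq s-b$, those with $j_\sigma<J$ or $j_\sigma>n-J$, and the rest. The parts are stable under $W$. They induce an orthogonal decomposition $X=X^-\oplus X^+\oplus X^0$. On $X^+$ we have $|y|>s+b$. Also $\dim X^0=O((w+b)D/n)$, so the blocks of $\B$ involving $X^0$ have rank $O((w+b)D/n)$.

We compute the other blocks up to operators of norm $O(n\theta^{b/2})$. By \eqref{w1}, \eqref{w2} and Lemma~\ref{Q}, the block on $X^-$ is then the isometry $\lambda$, and the blocks between $X^-$ and $X^+\oplus Z$ vanish. Note that $X^-=0$ if $s=0$. The term $\lambda c$ on $X^+$ may be dropped, and $Q$ may be replaced by $(U')^{\mathrm{cl}}$.

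It remains to describe the block on $X^+\oplus Z$. For $c\in X^+$ let $c_e^+$ be the part of $c_e$ with $j_\sigma>n-J$. As $e$ runs over $\Gamma\backslash\E$, the $c_e^+$ are isometric coordinates on the source $X^+$. The rest of $c_e$ comes from $c_{\bar e}^+$, and its coefficients are bounded by $\theta^b\|c\|_s$. In the same way, the truncations $c_e\bmod z^J$ are isometric coordinates on the target $X^+$. For $\varphi\in Y$, the truncation of $(W\varphi)_e$ is bounded by $\theta^b\|\varphi\|_o$. So the block is a direct sum over the orbits of vertices $v$. The summand at $v$ is
\begin{equation}\label{vertex}
\bigl(P_v,(c_f^+)_f\bigr)\longmapsto\Bigl(\sum_fc_f^+,\ \tfrac12\Bigl(P_v+\sum_{f\neq e}\ell_{fe}\,c_f^+\bmod z_e^J\Bigr)_e\Bigr).
\end{equation}
Here $e$ and $f$ run over the $q+1$ edges with origin $v$, and $z_e$ is the variable $z$ in the frame of $e$. The series $\ell_{fe}$ is $\ell_h$ for $h=g_{\bar f}^{-1}g_e$. The map \eqref{vertex} acts only on the factor $V_\sigma$ of $V$.

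The coordinates $z_e$ differ from each other by elements of $\GL_2(\OO_E)$. Choose a further such coordinate $u$, for which $u=\infty$ is not congruent to a point of $\sigma(\mathbb P^1(F_\p))$. Let $x_e$ and $x_e'$ be the values of $u$ at $z_e=0$ and $z_e=\infty$. The $x_e$ have distinct reductions, and $x_e'-x_e$ is a unit. Since $g_{\bar f}(\infty)=g_f(0)$, we have
\[
\ell_{fe}=L_{fe}-\log\frac{u-x_e'}{x_e-x_e'},
\]
where $L_{fe}$ is a primitive of $1/(u-x_f)$ at $x_e$ with bounded constant term. The last logarithm does not depend on $f$, and $\sum_{f\neq e}c_f^+\equiv\sum_fc_f^+\bmod z_e^J$. It can therefore be removed by a unipotent automorphism of the target, which together with its inverse has norm at most $n$. Up to the factor $\frac12$, the map \eqref{vertex} then becomes a direct sum of $D/(n+1)$ copies of $\Psi$.

By Proposition~\ref{local}, the resulting block diagonal operator is bounded below by $n^{-C}$ on a subspace of codimension $O(D/n)$. This exponent $C$ does not depend on $C_0$. For large $C_0$, the neglected terms have norm less than $n^{-C}$.
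\end{proof}

This already gives a non-vanishing theorem, with no condition on the weights away from $\p$.

\begin{thm}\label{nonvan}
Fix $\lambda\in\overline\QQ_p$, for example $\lambda=0$. The number of $\pi$ with $Y_\pi\subset H$ and $\Lambda_\p(\pi)=\lambda$ is $O_\lambda((w+\log n)D/n)$.
\end{thm}

\begin{proof}
We may assume $b+w<m$, since the bound is trivial otherwise. If $c\in H$ and $\Lambda c=\lambda c$, then $\pr(\lambda c-\Alt Qc)=0$. By Lemma~\ref{harm} there is a $P$ with $\B(c,P)=0$. Proposition~\ref{core} with $s=0$ bounds the dimension of the kernel of $\B$.
\end{proof}

Now choose $\lambda$ with $|\lambda|=\theta^{-s}$ and $|\lambda-\Lambda(\pi)|=\max(|\lambda|,|\Lambda(\pi)|)$ for all $\pi$ occurring in $H$. This is possible after enlarging $E$. Put
\[
R_\p=\lambda(\lambda-\Lambda)^{-1}\pr\colon Y\to Y .
\]
It acts on each $Y_\pi$ by a scalar in $\OO_E$. This scalar is a unit exactly when $Y_\pi\subset H$ and $v_\p(\Lambda(\pi))\geq-s$. Let $\Pi_\p$ be the projection of $Y$ onto the degrees $|y|\leq s$.

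\begin{cor}\label{resolvent}
Let $\delta$ be small and $0\leq s\leq m-\delta k$. For the norm $\|\cdot\|_s$,
\[
\rk_{\kappa^C}(R_\p)=O\bigl((w+\log\kappa)D/k\bigr),\qquad\rk_{\eta^2}(R_\p-\Alt_\p\Pi_\p)=O(\delta D).
\]
\end{cor}

\begin{proof}
Proposition~\ref{core} applies by \eqref{delta}. Both operators factor through $\Alt$, so it is enough to consider $c\in X$. If $\B(c',P)=(\lambda c,0)$, then $c'\in H$ and $(\lambda-\Lambda)c'=\lambda\pr c$. Together with the injectivity of $\Alt\iota$, this shows that $\B$ is invertible. It also shows that $R_\p c$ is the first component of $\B^{-1}(\lambda c,0)$. The first estimate now follows from \eqref{w1} and Proposition~\ref{core}.

Subtracting $\B(\Pi_\p c,0)$, we see that $R_\p c-\Pi_\p c$ is the first component of
\[
\B^{-1}\bigl(\lambda(1-\Pi_\p)c+\Alt Q\Pi_\p c,\ -\partial\Pi_\p c\bigr).
\]
Suppose that $c$ has no terms with $s-\beta<|y|<s+\beta$, where $\beta\geq1$. This imposes $O(\beta D/k)$ conditions. By \eqref{w1}, \eqref{w2} and Lemma~\ref{Q}, the argument of $\B^{-1}$ then has norm at most $Cn\theta^{\beta/2}\|c\|_s$. Take for $\beta$ a large constant multiple of $\delta k$ and apply \eqref{rank1}.
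\end{proof}

\section{Congruences between eigenforms}\label{sec6}

Let $\mathfrak c$ be an ideal, independent of the weight, that is divisible by $p$, by the conductors of all $\pi\in\Phi$ and by the primes at which $\K$ is not hyperspecial. For $\fa$ prime to $\mathfrak c$, let $t_\pi(\fa)$ be the eigenvalue of $T_\fa$ on $Y_\pi$. We need a Sturm bound that is polynomial in the weight. It follows from Siegel's classical maximum principle argument, which we recall.

\begin{lem}\label{sturm}
The vectors $(t_\pi(\fa))_{\mathrm N\fa\leq\kappa^C}$, for $\pi\in\Phi$, are linearly independent.
\end{lem}

\begin{proof}
Remove the Euler factors at $\mathfrak c$ from the Hilbert newforms attached to $\Phi$. This gives linearly independent adelic cusp forms of level $\Gamma_0(\mathfrak c^3)$. Suppose that a non-zero combination $\phi$ of them has vanishing Fourier coefficients for $\mathrm N\fa\leq T$. Let $\psi(g)=\prod_\gamma\phi(g\gamma)$, where $\gamma$ runs over $\GL_2(\widehat\OO_F)/\Gamma_0(\mathfrak c^3)$. By strong approximation, $\psi$ is a non-zero cusp form of level one. The sum $\kappa'$ of its weights is $O(\kappa)$.

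By reduction theory, $|\psi|$ attains its maximum $M$ at a matrix $\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$ with $y_\infty$ totally positive and $|y|_{\Ad}\geq C^{-1}$. Replace $y_\infty$ by $uy_\infty$ and divide the value of $\psi$ by $u^{\kappa'/2}$. The result extends to a holomorphic function $h(u)$ on $\operatorname{Re}u>0$, with $|h(u)|\leq M(\operatorname{Re}u)^{-\kappa'/2}$. The Fourier expansion writes $h$ as an absolutely convergent sum of multiples of exponentials $\exp(-\mu u)$. For the factor $\phi$ the exponents are $2\pi\sum_\tau\tau(\xi)y_\tau$, with $\xi$ totally positive and $\prod_\tau\tau(\xi)y_\tau\geq T/C$. For the other factors they are positive. So all exponents of $h$ are at least $\mu_0=T^{1/[F:\QQ]}/C$.

The maximum principle for the bounded function $h(u)\exp(\mu_0u)$ on $\operatorname{Re}u\geq\frac12$ gives
\[
M=|h(1)|\leq M\,2^{\kappa'/2}\exp(-\mu_0/2).
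\]
Hence $\mu_0=O(\kappa)$, and $T$ is bounded by a power of $\kappa$.
\end{proof}

\begin{prop}\label{proj}
There is a subset $\Phi'\subset\Phi$ such that $Y'=\bigoplus_{\pi\in\Phi'}Y_\pi$ has codimension $O(\delta D)$, and such that the projectors $Y'\to Y_\pi$ have norm at most $p^{\kappa\log\kappa/\delta}$ for every norm $\|\cdot\|_s$.
\end{prop}

\begin{proof}
Put $N=\#\Phi=O(D)$. By Lemma~\ref{sturm} there are ideals $\fa_1,\dots,\fa_N$ of norm at most $\kappa^C$ with
\[
\Delta=\det\bigl(\mathrm N\fa_i^{\kappa}\,t_\pi(\fa_i)\bigr)_{\pi,i}\neq0 .
\]
The entries are algebraic integers \cite[\S2]{shi}. The space $Y$ and its Hecke operators are defined over a number field $F'$ that does not depend on the weight. The Galois group of $F'$ permutes the rows, so $\Delta^2\in F'$. Since $B$ is totally definite, $V$ is a unitary representation of $\Gamma$ at every complex place of $F'$. So all complex conjugates of $t_\pi(\fa)$ are bounded by $\deg T_\fa\leq\mathrm N\fa^2$. Those of $\Delta$ are then bounded by $N!\,\kappa^{C\kappa N}$. By the product formula, the $p$-adic valuation of $\Delta$ is $O(D\kappa\log\kappa)$.

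The matrix $(t_\pi(\fa_i))$ has entries in $\OO_E$, and its determinant has the same valuation as $\Delta$. So only $O(\delta D)$ of its singular values are less than $p^{-\kappa\log\kappa/\delta}$. Perform Gaussian elimination, always with a pivot of largest absolute value, and stop before these singular values are reached. The rows and columns used form a square submatrix whose inverse has norm at most $p^{\kappa\log\kappa/\delta}$. Let $\Phi'$ be its set of rows. On $Y'$, this inverse expresses the projectors in terms of the $T_{\fa_i}$, which have norm at most $1$.
\end{proof}

We can now pass from singular values to eigenvalues.

\begin{cor}\label{weyl}
Let $\delta$ be small. Suppose that $R$ acts on each $Y_\pi$ by a scalar in $\OO_E$, and that $\rk_{\kappa^C}(R)=O((w+\log\kappa)D/k)$ for the norm $\|\cdot\|_s$. Let $\ee$ be an operator of norm $O(1)$ that preserves each $Y_\pi$. Then the number of unit eigenvalues of $\ee R$ is at most $\rk_\eta(\ee R)+O(\delta D)$.
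\end{cor}

\begin{proof}
It suffices to bound the number $M$ of unit eigenvalues on $Y'$. Put $\nu=\rk_\eta(\ee R)$ and assume $M>\nu$. The $M$-th exterior power of $\ee R|_{Y'}$ has a unit eigenvalue. So the product of the $M$ largest singular values of $\ee R|_{Y'}$ is at least $1$. By Proposition~\ref{proj}, each of them is at most $Cp^{\kappa\log\kappa/\delta}$. All but $O((w+\log\kappa)D/k)$ are at most $\kappa^C$, and all but $\nu$ are at most $\eta$. Taking logarithms, we get
\[
(M-\nu)\,\delta k\leq C\,\frac{(w+\log\kappa)D}{k}\cdot\frac{\kappa\log\kappa}{\delta}+CD\log\kappa=O(\delta^2kD).\qedhere
\]
\end{proof}

\section{Dimension formulae}\label{sec7}

To treat a general level and a fixed residual representation, we cut $Y$ by an idempotent $\ee$. We assume that $\ee$ is a linear combination, with coefficients $O(1)$, of double coset operators away from $p$.

A \emph{box} is a product $I$ of intervals of integers $I_\p\subset[0,(n_\p-w)/2]$. Let $\Pi_I$ be the projection onto $Y_I=\bigoplus_{y\in I}Y_y$. Counting monomials gives
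\begin{equation}\label{dimbox}
\dim Y_I=\dim Y\prod_\p\frac{\#I_\p}{n_\p+1}.
\end{equation}

\begin{prop}\label{dims}
Let $\delta$ be small. There is an $\alpha\in[0,1]$ with the following property. For all $s$ with $0\leq s_\p\leq m_\p$, the box $I=\prod_\p[0,s_\p]$ satisfies
\begin{align*}
\rk_{\eta^2}(\ee\Pi_I)&\leq\alpha\dim Y_I+O(\delta D),\\
\rk_{\eta^2}((1-\ee)\Pi_I)&\leq(1-\alpha)\dim Y_I+O(\delta D),
\end{align*}
where the ranks are taken for $\|\cdot\|_s$.
\end{prop}

\begin{proof}
The operator $\ee$ is bounded by $C$ for all the norms \eqref{gauss}. So its block $Y_y\to Y_{y'}$ has midpoint norm at most $C\prod\theta_\p^{|y_\p-y'_\p|/2}$. Let $I$ be any box, and let $y\in I$ have distance at least $\beta$ from the complement of $I$. Then, for the midpoint norm,
\begin{equation}\label{band}
\|(1-\Pi_I)\ee|_{Y_y}\|\leq C\max_\p\theta_\p^{\beta/2}.
\end{equation}
The norm $\|\cdot\|_s$ differs from the midpoint norm by the factor $\prod\theta_\p^{-\max(|y_\p|,s_\p)/2}$ in degree $y$. For $I=\prod[0,s_\p]$, it follows that \eqref{band} also holds for $\|\cdot\|_s$, and that the two norms are proportional on $Y_I$. Take for $\beta$ a large multiple of $\delta k$. At the cost of $O(\delta D)$, we may then replace $\ee\Pi_I$ and $(1-\ee)\Pi_I$ by $A_I=\Pi_I\ee|_{Y_I}$ and $1-A_I$. From now on we use the midpoint norm.

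Put $\rho(I)=\rk_{1/p}(A_I)$ and $\rho'(I)=\rk_{1/p}(1-A_I)$. We have
\begin{equation}\label{idem}
A_I-A_I^2=\Pi_I\ee(1-\Pi_I)\ee|_{Y_I}.
\end{equation}
So \eqref{band} gives $\rk_{\eta^4}(A_I-A_I^2)=O(\delta D)$. Apply the right half of \eqref{rank2} with $t=\eta^2$ and the left half with $t=1/p$. We find
\begin{equation}\label{coarse}
\rk_{\eta^2}(A_I)\leq\rho(I)+O(\delta D),\qquad\rk_{\eta^2}(1-A_I)\leq\rho'(I)+O(\delta D).
\end{equation}

We next show that $\rho$ and $\rho'$ are periodic. In frame coordinates, $\ee$ acts on the variables belonging to $S$ through elements of $\prod\Iw_\p$. Let $h\in\Iw_\p$ and $z=z_{\sigma_\p}$. On the circle $|z|=\theta_\p^{1/2}$, the function $h(z)/z$ lies within $\theta_\p^{1/2}$ of a constant in $\sigma_\p(\OO_{F_\p}^\times)$. So $(h(z)/z)^L$ is as close to $1$ as we wish, uniformly in $h$, once $L$ is divisible by a suitable constant $L_0$. Let $I'$ be a box obtained by translating $I$ by $L$ in the direction $\p$. Multiplication by $z^L$ is a multiple of an isometry $Y_I\to Y_{I'}$. It carries $A_I$ to $A_{I'}$ up to an operator of norm at most $1/p$. Thus $\rho(I)=\rho(I')$ and $\rho'(I)=\rho'(I')$.

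Choose $L\in[\delta k,2\delta k]$ divisible by $L_0$. By \eqref{delta} we have $1/L\leq\delta$. Let $I_0=[0,L-1]^S$ and put $\alpha=\rho(I_0)/\dim Y_{I_0}$. Now use \eqref{band} with constant $\beta$, together with \eqref{idem} and \eqref{rank2}. This gives
\[
\rho'(I_0)\leq(1-\alpha+O(\delta))\dim Y_{I_0}.
\]
Let $\tilde I$ be the union of the translates of $I_0$ by $L\ZZ^S$ that meet $I=\prod[0,s_\p]$. It is a box, and $\dim Y_{\tilde I}=\dim Y_I+O(\delta D)$. By \eqref{band}, the difference between $A_{\tilde I}$ and the direct sum of the operators attached to these translates has $\rk_{1/p}=O(D/L)$. Hence
\[
\rho(I)\leq\rho(\tilde I)\leq\alpha\dim Y_I+O(\delta D),
\]
and likewise $\rho'(I)\leq(1-\alpha)\dim Y_I+O(\delta D)$. We conclude by \eqref{coarse}.
\end{proof}

\section{The distribution of the slopes}\label{sec8}

We are now ready to prove the main result. The notation is that of \eqref{notation}.

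\begin{thm}\label{main}
Let $F$ be totally real, let $S$ be a non-empty set of primes above $p$, and let $\n$ be an ideal prime to $S$. If $[F:\QQ]$ is odd, assume that some prime divides $\n$ exactly once. Let $(k_\tau)$ be an even weight with all $k_\tau\geq 2$, $k\geq4$ and $w\leq k-2$. Let $\F$ be the set of newforms of this weight, trivial character and level $\n\prod_{\p\in S}\p$, with prescribed Atkin-Lehner signs at $S$. Then for all $x\in[0,1]^S$,
\[
\#\{f\in\F:v_\p(\L_\p(f))\geq-x_\p m_\p\text{ for all }\p\in S\}=\#\F\cdot\prod_{\p\in S}x_\p+O(\delta D).
\]
The same holds for the subset of $\F$ with a prescribed semisimple residual Galois representation. The implied constant depends only on $F$, $p$ and $\n$.
\end{thm}

\begin{proof}
Let $B$ be ramified at the infinite places and, if $[F:\QQ]$ is odd, at one prime that divides $\n$ exactly once. Let $\K_0$ be the level attached to an Eichler order whose reduced discriminant divides $\n$. Shrink it at one prime away from $p$ to a normal subgroup $\K$ as in Section~\ref{sec2}. Choose the $\epsilon_\p$ so that the harmonic cocycles have the prescribed signs.

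Let $\ee$ be the average over $\K_0/\K$. If a residual representation is prescribed, multiply $\ee$ by the corresponding idempotent of the $\OO_E$-algebra generated by the $T_\fa$. Then $\ee$ is as in Section~\ref{sec7}. Let $H_S$ be the intersection of the spaces $H$ for $\p\in S$. It suffices to prove the formula with each $\pi$ occurring in $H_S$ counted $\dim\ee Y_\pi$ times. The formula for newforms follows from this by M\"obius inversion over the level. Since $\dim Y=O(D)$, we may assume that $\delta$ is small.

For an idempotent $\ee'\in\{1,\ee,1-\ee\}$, let $\nu_{\ee'}(s)$ be the sum of $\dim\ee'Y_\pi$ over those $\pi$ in $H_S$ with $v_\p(\Lambda_\p(\pi))\geq-s_\p$ for all $\p$. Let the $s_\p$ be integers with $0\leq s_\p\leq m_\p-\delta k$, and put
\[
R=\prod_\p R_\p,\qquad\Pi=\prod_\p\Alt_\p\Pi_\p,\qquad I=\prod_\p[0,s_\p].
\]
Then $\nu_{\ee'}(s)$ is the number of unit eigenvalues of $\ee'R$. By Corollary~\ref{resolvent} and \eqref{rank1}, both $R$ and $1-R$ satisfy the hypothesis of Corollary~\ref{weyl}. Replacing the factors of $R$ one at a time, we also get
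\begin{equation}\label{approx}
\rk_{\eta^{3/2}}(R-\Pi)=O(\delta D).
\end{equation}

The $W_\p$ permute the orthants of $\ZZ^S$ simply transitively. So the idempotent $\Pi$ has rank $\dim Y_I+O(D/k)$. For the same reason, $\Pi=(\prod_\p\Alt_\p)\Pi_IT$ with an operator $T$ of norm at most $1$, which moves each orthant to the positive one. The operator $\ee$ commutes with the $\Alt_\p$. Hence Corollary~\ref{weyl}, Proposition~\ref{dims} and \eqref{approx} give
\[
\nu_\ee(s)\leq\alpha\dim Y_I+O(\delta D),\qquad\nu_{1-\ee}(s)\leq(1-\alpha)\dim Y_I+O(\delta D).
\]
Every non-unit eigenvalue of $R$ gives a unit eigenvalue of $1-R$. So Corollary~\ref{weyl} and \eqref{approx} also give
\[
\dim Y-\nu_1(s)\leq\dim Y-\dim Y_I+O(\delta D).
\]
As $\nu_1=\nu_\ee+\nu_{1-\ee}$, all three inequalities are equalities up to $O(\delta D)$. By \eqref{dimbox},
\begin{equation}\label{count}
\nu_1(s)=\dim Y\prod_\p\frac{s_\p}{n_\p}+O(\delta D),\qquad\nu_\ee(s)=\alpha\dim Y\prod_\p\frac{s_\p}{n_\p}+O(\delta D).
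\end{equation}

Apply the first formula to the set $\{\p\}$, with the other Iwahori subgroups absorbed into $\K$. This does not increase $\delta$. By Lemma~\ref{harm}, the main term at $s_\p=m_\p$ is exactly $\dim H$. By monotonicity, the formula for $\{\p\}$ therefore holds on all of $[0,m_\p]$. In particular, only $O(\delta D)$ eigenvalues of $\Lambda_\p$ have slope less than $-\lfloor m_\p-\delta k\rfloor$. Now take $s_\p=\lfloor m_\p-\delta k\rfloor$ in the second formula of \eqref{count}. We obtain
\[
\dim\ee H_S=\alpha\dim Y\prod_\p\frac{m_\p}{n_\p}+O(\delta D).
\]
Together with \eqref{count} and monotonicity, this proves the assertion for $\Lambda_\p$ in place of $\L_\p$. The factor $-2$ shifts all slopes by a constant, which is absorbed by the error term.
\end{proof}

If no residual representation is prescribed, the dimension formula for Hilbert cusp forms gives $\#\F\geq D/C$ for large $k$. We spell out the case of parallel weight. Here the product $\L_S(f)=\prod_{\p\in S}\L_\p(f)$ is the invariant relevant to an exceptional zero at the primes in $S$, see \cite{bdj}.

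\begin{cor}
Suppose that $F_\p=\QQ_p$ for all $\p\in S$. Let $\F$ be as in Theorem~\ref{main}, in parallel weight $k$ and with no residual condition. Then $\L_S(f)\neq0$ for all but a proportion $O(\log k/k)$ of the $f\in\F$. As $k\to\infty$, the distribution of
\[
-\frac{2(p+1)}{(p-1)k}\,v_p(\L_S(f)),\qquad f\in\F,
\]
converges to that of a sum of $\#S$ independent uniform variables on $[0,1]$.
\end{cor}

\begin{proof}
Here $w=0$ and $\kappa=k$. Apply Theorems~\ref{nonvan} and~\ref{main}.
\end{proof}

\begin{rem}
For $F=\QQ$, Theorem~\ref{main} gives the law of \cite{bp} for newforms of level $pN$, provided that some prime divides $N$ exactly once. It holds for every $p$, weight by weight and for each Atkin-Lehner sign. This includes the cases $(p,N)=(2,3)$ and $(3,2)$ tabulated in \cite{abgt}. Under its more restrictive hypotheses on $p$ and the residual representation, \cite{an} gives more, namely the exact values of almost all slopes.
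\end{rem}

\begin{rem}\label{limits}
Our results have three limitations. First, they say nothing about parallel weight when $F_\p\neq\QQ_p$, since $w$ is then at least $k-2$. That case would need a version of Proposition~\ref{local} in several variables. Second, the use of a definite quaternion algebra forces the condition on $\n$ in odd degree, which excludes tame level one over $\QQ$. Third, Theorem~\ref{nonvan} bounds the number of vanishing $\L$-invariants, but does not show that there are none.
\end{rem}

\end{document}
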